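\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Congruent Covering Density of Ellipsoids]{Dimension-Free Bounds on Congruent Covering Density of Ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the order of magnitude of the least density with which congruent ellipsoids can cover $\mathbb{E}^n$. Although the covering density of the ball grows at least linearly in $n$, the infimum over all ellipsoids lies between $1+5\times10^{-5}$ and $\sqrt{\pi e/2}=2.066\ldots$ for every $n\geq2$. Moreover, every convex body has a linear image whose congruent copies cover the space with density less than $e$.
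\end{abstract}
\maketitle

\section{Introduction}
As long as only translations are allowed, an ellipsoid packs and covers exactly as well as a ball. In 1991, A. Bezdek and W. Kuperberg \cite{BK} discovered that rotations change the situation: some ellipsoids can be packed in $\mathbb{E}^3$ more densely than in any lattice arrangement. Four years later, G. Fejes T\'oth and W. Kuperberg \cite{FK} found the same phenomenon for coverings. Their work leads to the following question: \emph{How thin can a covering of $\mathbb{E}^n$ by congruent ellipsoids be? Must its density tend to infinity with $n$, as it does for balls, or can it even be close to $1$}? For the background on coverings, we refer to \cite{Brass}, \cite{Survey} and \cite{RogersB}.

For a convex body $K\subset\mathbb{E}^n$, we write $\theta^c(K)$, $\theta^t(K)$ and $\theta^l(K)$ for its congruent, translative and lattice covering densities. The last two are affine invariants, while the first is not. The unit ball is denoted by $B_n$ and its volume by $\kappa_n$. The quantity in question is
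\begin{align}
\Theta_n=\inf\{\theta^c(E):\ E\ \textrm{is an ellipsoid in}\ \mathbb{E}^n\}.\nonumber
\end{align}

In $\mathbb{E}^2$, a theorem of R. Kershner \cite{Kershner} from 1939 states that
\begin{align}
\theta^c(B_2)=\frac{2\pi}{\sqrt{27}}.\nonumber
\end{align}
In 2003, A. Heppes \cite{Heppes} obtained the same value for ellipses which are sufficiently close to a circle. For long ellipses the classical method breaks down, since two members of a covering may cross each other.

In $\mathbb{E}^3$ and in all higher dimensions, the theorem of \cite{FK} gives every strictly convex body an affine image $K$ with $\theta^c(K)<\theta^l(K)$. In particular,
\begin{align}
\Theta_n<\theta^l(B_n),\qquad n\geq3.\nonumber
\end{align}
In the other direction, W. M. Schmidt \cite{Schmidt} proved in 1961 that $\theta^c(K)>1$ for every smooth convex body $K$. Since the shapes of ellipsoids do not form a compact set, this does not imply $\Theta_n>1$.

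For large $n$, the results of H. S. M. Coxeter, L. Few and C. A. Rogers \cite{CFR} and of I. Dumer \cite{Dumer} give
\begin{align}\label{ball}
\left(e^{-3/2}+o(1)\right)n\leq\theta^c(B_n)\leq\left(\tfrac12+o(1)\right)n\log n.
\end{align}
In 1957, Rogers \cite{Rogers} showed that every convex body satisfies
\begin{align}\label{rogers}
\theta^t(K)\leq n\log n+n\log\log n+5n.
\end{align}
Three preprints of 2026, by H. Li and X. Liu \cite{LiLiu} and by OpenAI \cite{OA1,OA2}, establish that $n\log n$ is the true order in the worst case. That is, there are absolute constants $c,C>0$ such that, for large $n$,
\begin{align}\label{worst}
cn\log n\leq\sup_K\theta^t(K)\leq\sup_K\theta^l(K)\leq Cn\log n.
\end{align}
We know of no earlier upper bound on $\Theta_n$ of smaller order than $n\log n$, and of no earlier nontrivial lower bound on it for $n\geq3$.

We prove that $\Theta_n$ neither tends to infinity nor approaches $1$.
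\begin{thm}\label{main}
For every $n\geq2$, we have
\begin{align}
1+5\times10^{-5}<\Theta_n<\sqrt{\frac{\pi e}{2}}=2.066\ldots.\nonumber
\end{align}
\end{thm}

The upper bound is achieved by $A_\tau B_n$ for small $\tau>0$, where
\begin{align}
A_\tau=\diag(1,\tau,\tau^2,\ldots,\tau^{n-1}).\nonumber
\end{align}
The same maps work for all convex bodies.
\begin{thm}\label{general}
If $K$ is a convex body in $\mathbb{E}^n$, $n\geq2$, then
\begin{align}
\limsup_{\tau\to0^+}\theta^c(A_\tau K)\leq\left(\frac{n}{n-1}\right)^{n-1}<e.\nonumber
\end{align}
\end{thm}

Together with (\ref{worst}), which is used nowhere else, this determines how much can be saved by allowing rotations.
\begin{cor}\label{ratio}
The suprema of $\theta^t(K)/\theta^c(K)$ and of $\theta^l(K)/\theta^c(K)$ over all convex bodies in $\mathbb{E}^n$ are both of exact order $n\log n$.
\end{cor}

The idea of placing strings of bodies in parallel tunnels, and of making differently shaped bodies congruent by an affine map, comes from \cite{BK} and \cite{FK}. The new point in our construction is that one body can form strings of arbitrarily many prescribed widths, all of nearly the same efficiency. The lower bound rests on an alternative: the boundary of a member of the covering is covered either by few neighbors, which overlap it deeply, or by many neighbors, which overlap one another. An alternative of this kind was used by Y. Li, M. Fu and Y. Zhang \cite{LFZ} for translates of a tetrahedron. We apply it to chords in a random direction, so that crossings cause no difficulty.

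\section{Geometric Lemmas}
Let $\pr:\mathbb{E}^n\to\mathbb{E}^{n-1}$ be the projection which deletes the last coordinate. For a convex body $K$ and $\ell>0$, define
\begin{align}
W(\ell)=\inte K\cap(\inte K-\ell\mathbf{e}_n),\qquad \Omega(\ell)=\pr W(\ell).\nonumber
\end{align}
Thus $\Omega(\ell)$ is the open convex set of the points over which $\inte K$ has a vertical chord longer than $\ell$. Put
\begin{align}
\gamma(K)=\frac{\vol(K)}{\sup_{\ell>0}\ \ell\vol_{n-1}(\Omega(\ell))}.\nonumber
\end{align}
Since $\kappa_n/\kappa_{n-1}=\int_{-1}^1(1-t^2)^{(n-1)/2}dt$ decreases with $n$ and $\kappa_n/\kappa_{n-2}=2\pi/n$, we have
\begin{align}\label{kappa}
\left(\frac{\kappa_n}{\kappa_{n-1}}\right)^2\leq\frac{2\pi}{n}.
\end{align}

\begin{lem}\label{gamma}
We have $\gamma(B_n)<\sqrt{\pi e/2}$, and $\gamma(K)\leq\left(\frac{n}{n-1}\right)^{n-1}$ for every convex body $K$.
\end{lem}
\begin{proof}
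For the ball, $\Omega(2/\sqrt n)$ is a ball of radius $\sqrt{1-1/n}$. By (\ref{kappa}),
\begin{align}
\gamma(B_n)\leq\frac{\sqrt n\,\kappa_n}{2\kappa_{n-1}}\left(\frac{n}{n-1}\right)^{\frac{n-1}{2}}<\sqrt{\frac{\pi e}{2}}.\nonumber
\end{align}

For a general body, write $m(\ell)=\vol_{n-1}(\Omega(\ell))$ and $s=\sup\ell m(\ell)$. In the open quadrant $\ell,z>0$, consider the disjoint sets
\begin{align}
U=\{(\ell,z):z^{n-1}<m(\ell)\},\qquad U'=\{(\ell,z):\ell z^{n-1}>s\}.\nonumber
\end{align}
The set $U'$ is open and convex. The set $U$ is nonempty, and it is convex by the Brunn--Minkowski inequality, because the length of a vertical chord is a concave function on $\pr K$. Take a line which separates them. Since $U'$ is closed under increasing either coordinate and approaches both axes, the line has the form $\ell/a+z/b=1$ with $a,b>0$, and $U$ lies below it. Therefore
\begin{align}
\vol(K)=\int_0^\infty m(\ell)\,d\ell\leq\int_0^ab^{n-1}\left(1-\frac{\ell}{a}\right)^{n-1}d\ell=\frac{ab^{n-1}}{n}.\nonumber
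\end{align}
The point $\left(\frac an,\frac{(n-1)b}{n}\right)$ is on the line and hence not in $U'$. So
\begin{align}
s\geq\frac{ab^{n-1}}{n}\left(\frac{n-1}{n}\right)^{n-1}\geq\left(\frac{n-1}{n}\right)^{n-1}\vol(K),\nonumber
\end{align}
as required.
\end{proof}

The next lemma is a well-known fact of Vitali type.
\begin{lem}\label{vitali}
If $P$ is a convex body in $\mathbb{E}^k$ and $\varepsilon>0$, then $[0,1]^k$ can be covered by finitely many positive homothets of $P$ with total volume less than $1+\varepsilon$.
\end{lem}
\begin{proof}
Let $\sigma<\infty$ be the infimum of the total volumes of such coverings. Place one homothet, of volume $p>0$, inside the cube. The rest of the cube is Jordan measurable, so it can be covered by finitely many axis-parallel cubes of total volume arbitrarily close to $1-p$. Covering each of them almost optimally gives $\sigma\leq p+(1-p)\sigma$. Hence $\sigma\leq1$.
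\end{proof}

Now we produce strings of different widths. Define a linear map of $\mathbb{E}^{n-1}$ by
\begin{align}
D_\tau=\sqrt\tau\,\diag(1,\tau,\ldots,\tau^{n-2}).\nonumber
\end{align}
It is essential below that $A_\tau$ and $D_\tau$ do not depend on $r$.

\begin{lem}\label{string}
Let $P$ be a compact subset of $\Omega(\ell)$ and let $r>0$. For every sufficiently small $\tau>0$, there are a rotation $R$ and a number $h>0$ such that
\begin{align}
(rD_\tau P)\times\mathbb{R}\subset RA_\tau K+h\mathbb{Z}\mathbf{e}_n\qquad\textrm{and}\qquad h\det D_\tau\geq\frac{\ell\det A_\tau}{r^{n-1}}.\nonumber
\end{align}
\end{lem}
\begin{proof}
Put $\lambda=r\sqrt\tau$ and $\mu=\sqrt\tau/r$. Then $\lambda\mu=\tau$, and both numbers tend to $0$ with $\tau$. Define
\begin{gather}
\mathbf{v}=(1,\lambda,\ldots,\lambda^{n-1}),\qquad \mathbf{w}=(\mu^{n-1},\ldots,\mu,1),\notag\\
\mathbf{f}_j=\lambda\mathbf{e}_j-\mathbf{e}_{j+1},\qquad 1\leq j\leq n-1.\notag
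\end{gather}
The vectors $\mathbf{f}_j$ form a basis of $\mathbf{v}^\perp$. Moreover,
\begin{align}\label{identities}
A_\tau\mathbf{w}=\mu^{n-1}\mathbf{v},\qquad \langle\mathbf{f}_j,A_\tau\mathbf{x}\rangle=\lambda\tau^{j-1}(x_j-\mu x_{j+1}).
\end{align}

Apply the Gram--Schmidt process in the order $\mathbf{f}_{n-1},\mathbf{f}_{n-2},\ldots,\mathbf{f}_1$. It gives an orthonormal basis of $\mathbf{v}^\perp$ of the form
\begin{align}
\mathbf{g}_i=\sum_{j=i}^{n-1}c_{ij}\mathbf{f}_j,\qquad 1\leq i\leq n-1.\nonumber
\end{align}
Since $\mathbf{f}_j\to-\mathbf{e}_{j+1}$, the matrix $(c_{ij})$ tends to the identity as $\tau\to0$. Let $R$ be the matrix with rows $\mathbf{g}_1,\ldots,\mathbf{g}_{n-1},\pm\mathbf{v}/|\mathbf{v}|$, where the sign is chosen so that $\det R=1$. Put $h=\ell\mu^{n-1}|\mathbf{v}|$. By (\ref{identities}),
\begin{align}\label{RA}
RA_\tau(\ell\mathbf{w})=\pm h\mathbf{e}_n,\qquad \pr(RA_\tau\mathbf{x})=rD_\tau\pr(S_\tau\mathbf{x}),
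\end{align}
where $S_\tau$ is the linear map given by $(S_\tau\mathbf{x})_n=x_n$ and
\begin{align}
(S_\tau\mathbf{x})_i=\sum_{j=i}^{n-1}c_{ij}\tau^{j-i}(x_j-\mu x_{j+1}),\qquad 1\leq i\leq n-1.\nonumber
\end{align}
As $\tau\to0$, the map $S_\tau$ tends to the identity and $\mathbf{w}$ tends to $\mathbf{e}_n$.

Since $W(\ell)$ is open and $P$ is compact, there is a finite union $W_0\subset W(\ell)$ of closed balls with $P\subset\pr W_0$. Both $W_0$ and $W_0+\ell\mathbf{e}_n$ are compact subsets of $\inte K$. Hence, for small $\tau$,
\begin{align}
S_\tau^{-1}W_0\subset K\qquad\textrm{and}\qquad S_\tau^{-1}W_0+\ell\mathbf{w}\subset K.\nonumber
\end{align}
Given $\mathbf{p}\in P$, choose $\mathbf{x}\in S_\tau^{-1}W_0$ with $\pr(S_\tau\mathbf{x})=\mathbf{p}$. The segment $[\mathbf{x},\mathbf{x}+\ell\mathbf{w}]$ lies in $K$. By (\ref{RA}), its image under $RA_\tau$ is a vertical segment of length $h$ over the point $rD_\tau\mathbf{p}$. This proves the inclusion.

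Finally, $h\geq\ell\tau^{(n-1)/2}r^{-(n-1)}$ and $\tau^{(n-1)/2}\det D_\tau=\det A_\tau$, which gives the inequality.
\end{proof}

The remaining two lemmas serve the lower bound. The first says that two elliptic arcs which stay close over an interval remain fairly close over an interval four times as long.

\begin{lem}\label{extension}
Let $Q_1,Q_2$ be concave quadratic polynomials on $\mathbb{R}$, let $w_i=\sqrt{Q_i}$ where $Q_i>0$, and let $f$ be the sum of $w_1+w_2$ and an affine function. Suppose that $\delta>0$, $p<q$, and
\begin{align}
w_1,w_2\geq140\delta,\qquad 0\leq f\leq\delta,\qquad f'\leq0\qquad\textrm{on}\ [p,q].\nonumber
\end{align}
Then $Q_1$ and $Q_2$ are positive on $[4p-3q,q]$, and on this interval
\begin{align}
w_1,w_2\geq28\delta,\qquad -45\delta\leq f\leq4\delta.\nonumber
\end{align}
\end{lem}
\begin{proof}
We may assume that $[p,q]=[0,1]$, so the larger interval is $[-3,1]$. By Taylor's formula, there is $y_0\in(0,1)$ with
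\begin{align}
\tfrac12f''(y_0)=f(1)-f(0)-f'(0)\geq-\delta.\nonumber
\end{align}
So the nonnegative numbers $k_i=-w_i''(y_0)$ satisfy $k_1+k_2\leq2\delta$.

Fix $i$ and $|s|\leq4$. Write $w=w_i(y_0)$, $w'=w_i'(y_0)$ and $T=w+w's$. Since $Q_i$ is quadratic,
\begin{align}
Q_i(y_0+s)=T^2-k_iws^2,\nonumber
\end{align}
and its concavity means that $(w')^2\leq k_iw$. Put $u=|s|\sqrt{k_i/w}$. Then $u^2\leq\frac{32}{140}<\left(\frac{12}{25}\right)^2$ and $|w's|\leq uw$. It follows that
\begin{align}
T\geq(1-u)w\geq\frac{13}{25}w,\qquad Q_i(y_0+s)=T^2-u^2w^2\geq(1-2u)w^2\geq\frac{w^2}{25}.\nonumber
\end{align}
Thus $w_i(y_0+s)\geq w/5\geq28\delta$, and
\begin{align}
T-w_i(y_0+s)=\frac{k_iws^2}{T+w_i(y_0+s)}\leq\frac{25}{18}\cdot16k_i.\nonumber
\end{align}
Adding the last inequality for $i=1,2$, we get
\begin{align}
f(y_0+s)\geq f(y_0)+f'(y_0)s-\frac{400}{9}\delta\geq-45\delta\qquad\textrm{for}\ -4\leq s\leq0.\nonumber
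\end{align}
This gives the lower bound on $[-3,0]$. For $y\in[-3,0]$, the concavity of $f$ gives $f(y)\leq f(0)+|y|(f(0)-f(1))\leq4\delta$. On $[0,1]$, both bounds hold by assumption.
\end{proof}

For an ellipsoid $E$ and a unit vector $\mathbf{v}$, we measure a set of chords parallel to $\mathbf{v}$ by the $(n-1)$-dimensional volume of its projection to $\mathbf{v}^\perp$. Let $\rho(\mathbf{v})\vol(E)$ be the measure of all chords of $E$ parallel to $\mathbf{v}$. A bar denotes the average over the unit sphere.

\begin{lem}\label{short}
For every $\alpha>0$, the measure of the chords of $E$ which are parallel to $\mathbf{v}$ and shorter than $\alpha$, averaged over $\mathbf{v}$, is at most $\frac{\pi^2}{4}\alpha^2\overline{\rho}^{\,3}\vol(E)$.
\end{lem}
\begin{proof}
We may assume that $TE=B_n$, where $T=\diag(t_1,\ldots,t_n)$. The map $T$ multiplies lengths in the direction $\mathbf{v}$ by $|T\mathbf{v}|$. Comparing the mean chord lengths of $E$ and $B_n$, we get $\rho(\mathbf{v})=|T\mathbf{v}|\kappa_{n-1}/\kappa_n$. By Bernoulli's inequality with exponent $n/2$ and by (\ref{kappa}), the proportion of chords shorter than $\alpha$ is
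\begin{align}
1-\left(1-\frac{\alpha^2|T\mathbf{v}|^2}{4}\right)_+^{\frac{n-1}{2}}\leq\frac n8\alpha^2|T\mathbf{v}|^2\leq\frac\pi4\alpha^2\rho(\mathbf{v})^2.\nonumber
\end{align}

It remains to show that $\overline{\rho^3}\leq\pi\overline{\rho}^{\,3}$. This is invariant under scaling, so let $\sum t_i^2=1$. For a standard Gaussian vector $\mathbf{z}$, the power mean inequality gives
\begin{align}
|T\mathbf{z}|\geq\sum t_i^2|z_i|\qquad\textrm{and}\qquad |T\mathbf{z}|^3\leq\sum t_i^2|z_i|^3.\nonumber
\end{align}
The length and the direction of $\mathbf{z}$ are independent. Writing $\mathsf{E}$ for the expectation, we obtain
\begin{align}
\frac{\overline{\rho^3}}{\overline{\rho}^{\,3}}=\frac{\mathsf{E}|T\mathbf{z}|^3}{(\mathsf{E}|T\mathbf{z}|)^3}\cdot\frac{(\mathsf{E}|\mathbf{z}|)^3}{\mathsf{E}|\mathbf{z}|^3}\leq\frac{\mathsf{E}|z_1|^3}{(\mathsf{E}|z_1|)^3}=\pi,\nonumber
\end{align}
which completes the proof.
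\end{proof}

\section{Congruent coverings of ellipsoids and convex bodies}
Let $N(K,L)$ be the least number of congruent copies of $K$ which cover the cube $[0,L]^n$. We use the standard formula
\begin{align}\label{density}
\theta^c(K)=\lim_{L\to\infty}\frac{N(K,L)\vol(K)}{L^n}.
\end{align}

\begin{proof}[\textbf{Proof of Theorem \ref{general}}]
Take $\varepsilon>0$, a number $\ell$ with $\Omega(\ell)\neq\varnothing$, and an $(n-1)$-dimensional convex body $P\subset\Omega(\ell)$. By Lemma \ref{vitali}, there are positive numbers $r_1,\ldots,r_m$ and points $\mathbf{a}_1,\ldots,\mathbf{a}_m$ such that
\begin{align}\label{base}
\bigcup_{i=1}^m\left(r_iP+\mathbf{a}_i+\mathbb{Z}^{n-1}\right)=\mathbb{E}^{n-1},\qquad \sum_{i=1}^mr_i^{n-1}<\frac{1+\varepsilon}{\vol_{n-1}(P)}.
\end{align}
For all sufficiently small $\tau$, Lemma \ref{string} applies to each of $r_1,\ldots,r_m$ and gives rotations $R_i$ and numbers $h_i$. Consider the $m$ lattice arrangements
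\begin{align}
R_iA_\tau K+(D_\tau\mathbf{a}_i,0)+\left(D_\tau\mathbb{Z}^{n-1}\times h_i\mathbb{Z}\right),\qquad 1\leq i\leq m.\nonumber
\end{align}
All their members are congruent to $A_\tau K$. The $i$-th arrangement covers the set $D_\tau(r_iP+\mathbf{a}_i+\mathbb{Z}^{n-1})\times\mathbb{R}$, so by (\ref{base}) they cover $\mathbb{E}^n$ together. The density of this covering is
\begin{align}
\sum_{i=1}^m\frac{\det A_\tau\cdot\vol(K)}{h_i\det D_\tau}\leq\frac{\vol(K)}{\ell}\sum_{i=1}^mr_i^{n-1}<\frac{(1+\varepsilon)\vol(K)}{\ell\vol_{n-1}(P)}.\nonumber
\end{align}
Letting $\varepsilon\to0$, letting $P$ exhaust $\Omega(\ell)$ and optimizing $\ell$, we conclude that
\begin{align}\label{limsup}
\limsup_{\tau\to0^+}\theta^c(A_\tau K)\leq\gamma(K).
\end{align}
The theorem now follows from Lemma \ref{gamma}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The upper bound follows from (\ref{limsup}) and Lemma \ref{gamma} with $K=B_n$.

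For the lower bound, fix an ellipsoid $E$ of volume $V$. With $\overline\rho$ as in Lemma \ref{short}, put
\begin{align}\label{parameters}
\alpha=\frac{1}{\sqrt3\,\pi\overline\rho},\qquad \delta=\frac{\alpha}{280}.
\end{align}
Let $E_1,\ldots,E_N$ be congruent copies of $E$ which cover $C=[0,L]^n$, where $N=N(E,L)$. By minimality, each of them meets $C$. Let $M(\mathbf{x})$ be the number of copies containing $\mathbf{x}$. Then
\begin{align}\label{excess}
\int_{\{M\geq2\}}M\leq2\int(M-1)_+\leq2(NV-L^n).
\end{align}

Fix a unit vector $\mathbf{v}$, and let $S_i$ be the projection of $\inte E_i$ to $\mathbf{v}^\perp$. For $\mathbf{y}\in S_i$, the \emph{chord} $(i,\mathbf{y})$ is
\begin{align}
E_i\cap(\mathbf{y}+\mathbb{R}\mathbf{v})=\mathbf{y}+[b_i(\mathbf{y}),a_i(\mathbf{y})]\mathbf{v}.\nonumber
\end{align}
We identify it with the interval $[b_i,a_i]$ and call $a_i$ its \emph{top}. The function $a_i+b_i$ is affine, and the half-length $w_i=(a_i-b_i)/2$ is the square root of a concave quadratic polynomial. The measure of a set of chords is obtained by summing over $i$. All the sets below are semialgebraic, and hence measurable.

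We call the chord $(i,\mathbf{y})$ \emph{good} if its length is at least $\alpha$ and its intersection with $\bigcup_{j\neq i}E_j$ has total length at most $\delta$. Otherwise we call it \emph{bad}. We say that $(i,\mathbf{y})$ is \emph{linked} to $(j,\mathbf{y})$ if both chords are good and $b_j\leq a_i<a_j$. In this case
\begin{align}\label{link}
0\leq a_i-b_j\leq\delta\qquad\textrm{and}\qquad [a_i,a_i+279\delta]\subset[b_j,a_j].
\end{align}
Let $\nu$ be the measure of all chords, $\nu_{\rm bad}$ the measure of the bad chords, and $\nu_{\rm link}$ the measure of the chords which are linked to some chord. We proceed in three steps.

\smallskip
\noindent\textbf{Step 1. $\nu_{\rm link}\leq\nu/2$.} Fix $i$ and a line in $\mathbf{v}^\perp$ with coordinate $y$, which meets $S_i$ in an interval $I$. By Fubini's theorem, it suffices to show that the points $y\in I$ for which $(i,y)$ is linked to some chord have measure at most $|I|/2$.

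For $j\neq i$, put $f_j=a_i-b_j$. This is the sum of $w_i+w_j$ and an affine function, so it is concave. Let
\begin{align}
G_j=\{y\in I:\ (i,y)\ \textrm{is linked to}\ (j,y)\ \textrm{and}\ f_j'(y)\leq0\}.\nonumber
\end{align}
We consider only those $j$ for which $G_j$ has positive measure, and write $p_j=\inf G_j$ and $q_j=\sup G_j$. By (\ref{link}) and continuity, the inequalities
\begin{align}
w_i,w_j\geq140\delta,\qquad f_j'\leq0,\qquad 0\leq f_j\leq\delta\nonumber
\end{align}
hold at $p_j$ and $q_j$. The first two extend to $[p_j,q_j]$ by concavity, and then the third extends by monotonicity. By Lemma \ref{extension}, the interval $J_j=[4p_j-3q_j,q_j]$ is contained in $I\cap S_j$, and on $J_j$ we have
\begin{align}
a_i-4\delta\leq b_j\leq a_i+45\delta,\qquad a_j\geq b_j+56\delta.\nonumber
\end{align}
So, for every $y\in J_j$, the chord $(j,y)$ contains $[a_i+45\delta,a_i+52\delta]$.

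Suppose that $y\in J_j\cap G_k$ with $k\neq j$. By (\ref{link}), the good chord $(k,y)$ would contain this interval of length $7\delta$ as well, which is impossible. Hence
\begin{align}\label{avoid}
J_j\cap G_k=\varnothing\qquad\textrm{for}\ k\neq j.
\end{align}
It follows that the intervals $J_j$ have disjoint interiors. Indeed, if $q_k\leq q_j$ and the interiors of $J_j$ and $J_k$ meet, then $4p_j-3q_j<q_k\leq q_j$. So $J_j$ contains every point of $G_k$ which is close enough to $q_k$, contrary to (\ref{avoid}). Therefore
\begin{align}
\sum_j|G_j|\leq\frac14\sum_j|J_j|\leq\frac14|I|.\nonumber
\end{align}
Reversing the direction of the line gives the same bound for the links with $f_j'(y)\geq0$. This completes Step 1.

\smallskip
\noindent\textbf{Step 2. $\nu_{\rm bad}\geq\nu/4-O(L^{n-1})$.} If the top of a good chord $(i,\mathbf{y})$ is not in $\inte C$, then $E_i$ meets $\partial C$. So the chord lies within distance ${\rm diam}(E)$ of $\partial C$. A part of it of length at least $279\delta$ belongs to no other $E_j$, and these parts are pairwise disjoint. Hence such chords have measure $O(L^{n-1})$, where the constant depends only on $E$.

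Now let $(i,\mathbf{y})$ be a good chord whose top is in $\inte C$. The points just above its top are covered by finitely many closed sets. So we can assign to it a chord $(j,\mathbf{y})$ with $b_j\leq a_i<a_j$.

On each line $\mathbf{y}+\mathbb{R}\mathbf{v}$, this assignment is injective. Indeed, suppose that $(j,\mathbf{y})$ is assigned to two different good chords $(i,\mathbf{y})$ and $(k,\mathbf{y})$, where $a_i\leq a_k$. Then $j\neq k$ and
\begin{align}
[a_k-\alpha,a_k]\subset[a_i-\alpha,a_i]\cup[a_i,a_k]\subset[b_i,a_i]\cup[b_j,a_j],\nonumber
\end{align}
so $(k,\mathbf{y})$ is not good, a contradiction.

If a good chord is not linked to any chord, then the chord assigned to it is bad. Integrating over $\mathbf{y}$, we get
\begin{align}
\nu-\nu_{\rm bad}\leq\nu_{\rm link}+\nu_{\rm bad}+O(L^{n-1}).\nonumber
\end{align}
Together with Step 1, this completes Step 2.

\smallskip
\noindent\textbf{Step 3. Averaging over $\mathbf{v}$.} By (\ref{excess}) and Fubini's theorem, the chords which meet the other ellipsoids in a length greater than $\delta$ have measure at most $2(NV-L^n)/\delta$. Every other bad chord is shorter than $\alpha$. Since the $E_i$ are congruent to $E$, the average of $\nu$ over $\mathbf{v}$ is $NV\overline\rho$. Step 2 and Lemma \ref{short} therefore give
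\begin{align}
\frac14NV\overline\rho\leq\frac{\pi^2}{4}\alpha^2\overline\rho^{\,3}NV+\frac{2(NV-L^n)}{\delta}+O(L^{n-1}).\nonumber
\end{align}
By (\ref{parameters}), the first term on the right equals $NV\overline\rho/12$. We divide by $NV\geq L^n$ and let $L\to\infty$. By (\ref{density}),
\begin{align}
1-\frac{1}{\theta^c(E)}\geq\frac{\delta\overline\rho}{12}=\frac{1}{3360\sqrt3\,\pi}.\nonumber
\end{align}
Since $E$ was arbitrary,
\begin{align}
\Theta_n\geq1+\frac{1}{3360\sqrt3\,\pi}>1+5\times10^{-5},\nonumber
\end{align}
which finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{ratio}}]
Given $K$, Theorem \ref{general} provides $\tau$ with $\theta^c(A_\tau K)<e$, while $\theta^t(A_\tau K)=\theta^t(K)$. Since $\theta^c\geq1$, we have
\begin{align}
\frac1e\sup_K\theta^t(K)\leq\sup_K\frac{\theta^t(K)}{\theta^c(K)}\leq\sup_K\theta^t(K).\nonumber
\end{align}
The same holds for $\theta^l$, and the corollary follows from (\ref{worst}).
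\end{proof}

\begin{rem}
If $K=P\times[0,1]$, then $\gamma(K)=1$. So, by (\ref{limsup}), every cylinder has linear images whose congruent covering density is arbitrarily close to $1$. This applies, for example, to the circular cylinder in $\mathbb{E}^3$. Thus the lower bound in Theorem \ref{main} does not extend to the affine images of every convex body which fails to tile.
\end{rem}

\begin{rem}
Theorem \ref{main} gives the order of $\Theta_n$, but not its exact value or its limit. The constant $5\times10^{-5}$ has not been optimized, and we do not know whether $\Theta_n$ tends to $\sqrt{\pi e/2}$.
\end{rem}

\end{document}
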